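\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\I{\mathcal{I}}
\def\V{\mathcal{V}}
\def\Hr{\mathcal{H}_r}
\def\bD{\mathbf{D}}
\def\bS{\mathbf{S}}
\def\bV{\mathbf{V}}
\def\bW{\mathbf{W}}
\def\vep{\varepsilon}
\newcommand{\loc}[1]{\|#1\|_{\mathrm{loc}}}

\title{Guarantees of Adaptive Single-Qubit Measurements\\ for Low Rank State Tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reconstruction of an $n$-qubit state of rank at most $r$, to accuracy $\vep$ in trace norm, when the qubits of each copy must be measured one at a time. For fixed $r$, unrestricted measurements need $\Theta(2^n/\vep^2)$ copies. Single-qubit measurements are known to come close to this for pure states, but for $r\geq2$ the best published bound is $O(n3^n/\vep^2)$. We prove that for every fixed $r\geq 2$,
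\[
N=2^{\,n+O(n^{1-1/r})}\big/\vep^2
\]
copies suffice with adaptively chosen single-qubit bases, at every accuracy and with no assumption on the eigenvalues. This determines the optimal exponent. For $r=2$ the bound improves to $O(n^{10}2^n/\vep^2)$. Adaptivity is essential: for small $\vep$, nonadaptive schemes need
\[
N\geq c\,(9/4)^n\big/(n^2\vep^2)
\]
copies already at rank two. The algorithm takes one step in a tangent space of the low rank manifold. Its analysis rests on a new isometry property of single-qubit measurements on that space, and on a reweighting that controls the normal component through positivity.
\end{abstract}

\section{Introduction}\label{sec:intro}
Quantum state tomography asks for a description of an unknown state from measurements of independent copies. A state of $n$ qubits is a positive semidefinite matrix $\rho\in\C^{d\times d}$ of unit trace, where $d=2^n$. Many states prepared in experiments have low rank, which leads to the problem of finding $\widehat\rho$ such that
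\begin{equation}\label{eq:problem}
\|\widehat\rho-\rho\|_1\leq\vep,\qquad\mbox{given that }\rank(\rho)\leq r.
\end{equation}
With arbitrary measurements, $\Theta(dr/\vep^2)$ copies are necessary and sufficient \cite{HHJWY,OW,SSW}. The optimal measurements are highly entangled, so it is natural to ask how much is lost by measuring each qubit separately.

The answer is known at the two extreme ranks. For $r=1$ only logarithmic factors are lost \cite{GGHSS}. For $r=d$ the cost rises from $4^n/\vep^2$ to $10^n/\vep^2$, up to a factor $\sqrt n$ \cite{ADLY}. For a fixed rank $r\geq2$, the least exponent $a$ for which $d^{a+o(1)}/\vep^2$ copies suffice has only been known to lie between $1$ and $\log_23$, the upper bound being due to \cite{GKKT}. We determine this exponent in the following model.

\medskip\noindent\textbf{Measurement model.} The qubits of each copy are measured in the order $1,\dots,n$, each in an orthonormal basis of $\C^2$. The basis may depend on all earlier outcomes, from this copy and from previous ones.
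\medskip

Our starting point is the analysis of Riemannian optimization for matrix completion by Wei, Cai, Chan and Leung \cite{WCCL}. They use the fact that a low rank matrix is quadratically closer to the tangent space at a rough estimate than to the estimate itself. The measurements therefore have to be inverted only on that tangent space, provided that they do not amplify the small normal component.
{\it We first show that adaptive single-qubit measurements can be designed to meet both requirements. Together with a resampled initialization, this solves \eqref{eq:problem} with $d^{1+o(1)}/\vep^2$ copies for every fixed rank. We then show that no nonadaptive scheme can do so once $r\geq2$.}

\subsection{Notations and Organization of the Manuscript}
Section~\ref{sec:algs} contains the algorithms, their guarantees and a discussion of earlier work. The guarantees are proved in Sec.~\ref{sec:proofs}, and Sec.~\ref{sec:conclusion} lists what remains open. The appendices collect standard tools and prove the technical lemmas.

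We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the spectral, Frobenius and trace norms, and $\sigma_i$ for the $i$-th largest singular value, which is zero when $i$ exceeds the rank. Projections are orthogonal. The letters $C,c$ denote positive absolute constants. Throughout, $n\geq2$, $1\leq r<d$ and $0<\vep,\delta<1/2$. Set
\begin{equation}\label{eq:Lambda}
\Lambda_1=1,\qquad\Lambda_2=64n,\qquad\Lambda_k=\exp\big(60\,n^{1-1/k}\big)\quad(k\geq3).
\end{equation}

The measurement of one copy is described by a \emph{tree}. A node $y$ of depth $|y|=j$ is a unit product vector in $(\C^2)^{\otimes j}$, and the root is the scalar $1$. If $j<n$, the node is \emph{internal} and has the children $y0=y\otimes a_0$ and $y1=y\otimes a_1$, where $(a_0,a_1)$ is an orthonormal basis of $\C^2$ depending on $y$. The nodes of each depth form an orthonormal basis. Let $J_y:x\mapsto y\otimes x$ be the isometry from the remaining qubits into the whole space. For $M\in\C^{d\times d}$ and $W\in\C^{d\times r}$ we write
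\[
M_y=J_y^*MJ_y,\qquad W_y=J_y^*W .
\]
The node $y$ is reached with probability $\tr\rho_y$. If projections $\Pi_{y0},\Pi_{y1}$ are attached to its children, we put $\Pi_{y0}\oplus\Pi_{y1}=a_0a_0^*\otimes\Pi_{y0}+a_1a_1^*\otimes\Pi_{y1}$.

\section{Algorithms and Main Results}\label{sec:algs}
All copies are consumed by one subroutine. It estimates low dimensional compressions of the blocks $\rho_y$ and returns an error bar for each.

\begin{lemma}\label{lem:probe}
Fix a tree, a depth $j<n$, a number $0<\eta\leq1$, and for each node $y$ of depth $j$ a projection $S_y$ of rank at most $2r$ on the last $n-j$ qubits. There is a procedure {\tt probe} that makes single-qubit measurements on at most $Cr^3d\log(d/\delta)/\eta^2$ copies and returns Hermitian matrices $G_y=S_yG_yS_y$ and numbers $t_y>0$ such that, with probability at least $1-\delta$,
\begin{equation}\label{eq:probe}
\|G_y-S_y\rho_yS_y\|_1\leq t_y\ \mbox{ for all }y\mbox{ of depth }j,\qquad\sum_{|y|=j}t_y\leq\eta .
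\end{equation}
\end{lemma}
We call $\eta$ the tolerance, and we say that a call \emph{succeeds} if \eqref{eq:probe} holds. Every call uses fresh copies, so the tree and the projections may depend on earlier calls.

\subsection{Local Refinement}
Let $U\in\C^{d\times r}$ have orthonormal columns, $\Pi=UU^*$, and $\V=\{W\in\C^{d\times r}:U^*W=0\}$. Then
\begin{equation}\label{eq:split}
\rho=\Pi\rho\Pi+VU^*+UV^*+E,\qquad V=(I-\Pi)\rho U\in\V,\qquad E=(I-\Pi)\rho(I-\Pi)\succeq0 .
\end{equation}
The first three terms lie in the tangent space of the manifold of Hermitian rank $r$ matrices at a point with the same range as $U$. The last is the normal component. If $\tr E\leq\eta$, the matrix $V$ can still be of order $\sqrt\eta$. Our aim is to estimate it to order $\eta$.

Given a tree, let $\Pi_y$ be the projection onto the range of $U_y$. For internal $y$ define
\begin{equation}\label{eq:Ay}
S_y=\Pi_{y0}\oplus\Pi_{y1},\qquad Q_y=S_y-\Pi_y,\qquad\A_y(W)=Q_yW_yU_y^*\quad(W\in\V).
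\end{equation}
Since $U_y=a_0\otimes U_{y0}+a_1\otimes U_{y1}$, we have $\Pi_y\preceq S_y$. Hence $Q_y$ is a projection with $Q_yU_y=0$, and \eqref{eq:split} gives
\begin{equation}\label{eq:obs}
Q_y\rho_y\Pi_y=\A_y(V)+Q_yE_y\Pi_y,\qquad Q_y\rho_yQ_y=Q_yE_yQ_y .
\end{equation}
The first identity is a linear measurement of $V$, contaminated by the normal component. The second reveals the nodes where the contamination can be large, because $E_y$ is positive semidefinite. Algorithm~\ref{alg:refine} gives such nodes little weight. It then aims the next tree at the directions of $\V$ that have received the least weight so far. In the last line, $\Hr$ maps a Hermitian matrix to a nearest state of rank at most $r$ in trace norm.

\begin{algorithm}[ht]
\caption{Reweighted Tangent Space Step}\label{alg:refine}
\begin{algorithmic}
\STATE\textbf{Input}: $U$, a Hermitian estimate $X_0$ of $\Pi\rho\Pi$, and $0<\eta\leq1$
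\STATE\textbf{Set} $\gamma=1/(4nr^2\Lambda_r^2)$ and $L=\lceil4\log(dr)/\gamma\rceil$. All sums over $y$ run over internal nodes.
\FOR{$l=1,\dots,L$}
\STATE 1. $\K_l=\exp\big(-\sum_{i<l}\F_i\big)$, an operator on $\V$
\STATE 2. Choose a tree for $\K_l$ as in Lem.~\ref{lem:tangent}, and form $S_y,Q_y,\A_y$ by \eqref{eq:Ay}
\STATE 3. Call {\tt probe} with tolerance $\eta$ at each depth $j<n$ to obtain $G_y,t_y$
\STATE 4. $w_y=|\tr(Q_yG_y)|+t_y+\frac{\eta}{r}\|U_y\|_F^2$
\STATE 5. $f_l(W)=\frac{\eta}{r}\sum_yw_y^{-1}\|Q_yG_y\Pi_y-\A_y(W)\|_F^2$ \ and \ $\F_l=\frac{\eta}{r}\sum_yw_y^{-1}\A_y^*\A_y$
\ENDFOR
\STATE\textbf{Output}: $\widehat\rho=\Hr(X_0+\widehat VU^*+U\widehat V^*)$, where $\widehat V$ minimizes $\sum_lf_l$ over $\V$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Local Refinement]\label{thm:local}
Let $\rho$ be a state of rank at most $r$. Suppose
\begin{equation}\label{eq:cond}
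\tr\big((I-\Pi)\rho\big)\leq\eta\qquad\mbox{and}\qquad\|X_0-\Pi\rho\Pi\|_1\leq\eta .
\end{equation}
If all calls to {\tt probe} succeed, the output of Alg.~\ref{alg:refine} satisfies
\[
\|\widehat\rho-\rho\|_1\leq36\,nr\Lambda_r\,\eta .
\]
\end{theorem}

\subsection{Initialization and Recovery Guarantees}
To meet \eqref{eq:cond}, Alg.~\ref{alg:init} climbs the tree of the computational basis. At each node it joins the subspaces found at the two children and returns to dimension $r$ by hard thresholding. Within this algorithm the $\Pi_y$ are computed from the data, and not from $U$.

\begin{algorithm}[ht]
\caption{Initialization via Resampled Hard Thresholding}\label{alg:init}
\begin{algorithmic}
\STATE\textbf{Set} $\Pi_y=1$ at every leaf $y$.
\FOR{$j=n-1,\dots,0$}
\STATE 1. $S_y=\Pi_{y0}\oplus\Pi_{y1}$ for all $y$ of depth $j$
\STATE 2. Call {\tt probe} with tolerance $\eta/n$ at depth $j$ to obtain $G_y,t_y$
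\STATE 3. Regard $G_y$ as acting on the range of $S_y$, and let $\Pi_y$ project onto eigenvectors for its $\min\{r,2^{n-j}\}$ largest eigenvalues
\ENDFOR
\STATE\textbf{Output}: $\Pi=UU^*=\Pi_{\rm root}$ and $X_0=\Pi G_{\rm root}\Pi$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:init}
If $\rank(\rho)\leq r$ and all calls to {\tt probe} succeed, the output of Alg.~\ref{alg:init} satisfies \eqref{eq:cond}.
\end{lemma}

Take $\eta=\vep/(36nr\Lambda_r)$. The two algorithms make $n(L+1)$ calls, where $L\leq Cn^2r^2\Lambda_r^2$. Allow each call the failure probability $\delta/(n(L+1))$. Since $\log L\leq Cn$, the total number of copies is at most $C(n^3+nL)r^3d\log(d/\delta)/\eta^2$. A union bound, Lem.~\ref{lem:init} and Thm.~\ref{thm:local} now give our main result.

\begin{theorem}[Recovery Guarantee]\label{thm:main}
Let $\rho$ be any $n$-qubit state of rank at most $r$. With probability at least $1-\delta$, Alg.~\ref{alg:init} followed by Alg.~\ref{alg:refine} returns a state $\widehat\rho$ with $\|\widehat\rho-\rho\|_1\leq\vep$. It uses adaptive single-qubit measurements on
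\[
N\leq C\,n^5r^7\Lambda_r^4\;\frac{d\log(d/\delta)}{\vep^2}
\]
copies. For constant $\delta$, this is $O(n^{10}d/\vep^2)$ when $r=2$, and $d^{1+o(1)}/\vep^2$ whenever $r=o(\log n)$.
\end{theorem}

The exponents of $d$ and $\vep$ are optimal, by the lower bound $\Omega(dr/\vep^2)$ for arbitrary measurements \cite{SSW}.

The next theorem shows that the trees have to depend on the data. Call a scheme \emph{nonadaptive} if, before any outcome is seen, it fixes for each copy a measurement with finitely many effects $\mu_sss^*$, where $\mu_s>0$ and $s$ is a unit product vector. The choice may be random. Pauli measurements are of this form, and so is every tree. Thus adaptivity within a copy is still allowed.

\begin{theorem}[Necessity of Adaptivity]\label{thm:lower}
Let $n$ be sufficiently large and $\vep\leq d^{-2}$. A nonadaptive scheme that solves \eqref{eq:problem} with probability at least $2/3$ for every state of rank at most two uses at least $c\,(9/4)^n/(n^2\vep^2)$ copies.
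\end{theorem}

\subsection{Related Work}
Gross et al.\ \cite{GLFBE} brought low rank matrix recovery to tomography. With two-outcome Pauli observables this approach needs about $r^2d^2/\vep^2$ copies \cite{FGLE}, and Riemannian gradient descent was analyzed in that model in \cite{HKYCH}. Gu\c{t}\u{a}, Kahn, Kueng and Tropp \cite{GKKT} obtained $O(nr^23^n/\vep^2)$ with Pauli bases. Grewal, Gupta, He, Sen and Singhal \cite{GGHSS} asked whether entanglement within a copy is needed for pure states, and showed that $\widetilde O(2^n/\vep^2)$ nonadaptive Pauli measurements suffice. Their algorithm merges conditional states along a binary tree. Algorithm~\ref{alg:init} is a subspace version of that idea, and {\tt probe} is a form of direct fidelity estimation \cite{FL}. {\it By Thm.~\ref{thm:lower}, the nonadaptive guarantee of \cite{GGHSS} does not extend to rank two. By Thm.~\ref{thm:main}, adaptivity restores its exponent at every fixed rank.}

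For unrestricted rank, adaptivity gives essentially no gain in trace norm, either for general single-copy measurements \cite{CHLLS} or for single-qubit measurements \cite{ADLY}. Adaptive lower bounds at low rank appear in \cite{NZ}. An exponential gain under Pauli measurements was shown in \cite{GQZGW} for a specially constructed discrete family. The gain found here holds for the class of all states of rank at most two.

Several ingredients are borrowed. The step in a tangent space followed by hard thresholding comes from \cite{Van,WCCL}. From \cite{WCCL} we also take resampling and the separation of the error into a tangent term, a normal term and a cross term. Our weights play the role that trimming and the asymmetric isometry property play there. The rule for $\K_l$ is the matrix multiplicative weights method \cite{AK}. The tree that makes two outcome distributions uniform is from Gupta, He and O'Donnell \cite{GHO}, who use it to certify pure states. Related constructions distinguish two pure states \cite{WSHV} and estimate a single parameter optimally \cite{ZZJ}. Without a rank assumption, local measurements can lose a factor exponential in $n$ \cite{LW}. We are not aware of an earlier bound like Lem.~\ref{lem:rank} for general fixed rank.

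\section{Proofs}\label{sec:proofs}
We begin with two isometry properties. They and Lem.~\ref{lem:probe} are proved in Appendix~\ref{app:lemmas}.

\subsection{Technical Lemmas}
A \emph{family} $\bD=(D_\alpha)$ is a finite list of matrices of the same size. Its rank, singular values and Frobenius norm are those of the matrix obtained by stacking the $D_\alpha$ vertically. Multiplication by a matrix on either side acts on each member and does not increase the rank. For a family of $2^m\times2^m$ matrices, define the seminorm
\[
\loc{\bD}=\max_{\text{trees on $m$ qubits}}\ \sum_{\text{leaves }s}\|s^*\bD s\|_F,\qquad\mbox{where }\ \|s^*\bD s\|_F=\Big(\sum_\alpha|s^*D_\alpha s|^2\Big)^{1/2}.
\]
The maximum exists by compactness.

\begin{lemma}[Isometry Property for Low Rank Families]\label{lem:rank}
If $0\leq m\leq n$ and $\bD$ has rank at most $k$, then
\[
\Lambda_k^{-1}\|\bD\|_F\leq\loc{\bD}\leq\sqrt k\,\|\bD\|_F .
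\]
\end{lemma}

\begin{lemma}[Isometry Property on the Tangent Space]\label{lem:tangent}
Let $Q_y$ and $\A_y$ be as in \eqref{eq:Ay}, and let sums run over internal nodes.
\begin{enumerate}
\item[(a)] For every tree and every $W\in\V$, we have $\sum_y\|Q_yW_y\|_F^2\leq\|W\|_F^2$.
\item[(b)] For every positive semidefinite operator $\K$ on $\V$ there is a tree such that
\[
\sum_y\sqrt{\tr(\K\A_y^*\A_y)}\geq\frac{\sqrt{\tr\K}}{\sqrt r\,\Lambda_r}.
\]
\end{enumerate}
\end{lemma}
Part (b) bounds a sum of norms and not a sum of their squares. This is what makes the tree useful for all possible weights $w_y$, which are known only after the tree has been measured.

\subsection{Proof of Theorem~\ref{thm:local}}
We first analyze a single round.

\begin{lemma}\label{lem:round}
Under the assumptions of Thm.~\ref{thm:local}, every round $l$ satisfies
\[
f_l(V)\leq\frac{4n\eta^2}{r},\qquad0\preceq\F_l\preceq\I,\qquad\tr(\K_l\F_l)\geq\gamma\tr\K_l .
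\]
\end{lemma}
\begin{proof}
Since $Q_y\preceq S_y$, \eqref{eq:probe} and \eqref{eq:obs} give $|\tr(Q_yG_y)-\tr(Q_yE_y)|\leq t_y$. Therefore
\begin{equation}\label{eq:w}
\max\Big\{\tr(Q_yE_y),\ t_y,\ \frac\eta r\|U_y\|_F^2\Big\}\leq w_y\leq\tr E_y+2t_y+\frac\eta r\|U_y\|_F^2 .
\end{equation}
At each depth, $\sum\tr E_y=\tr E\leq\eta$, $\sum t_y\leq\eta$ and $\sum\|U_y\|_F^2=r$. Summing over the $n$ depths yields $\sum_yw_y\leq4n\eta$.

The cross term is controlled by the positivity of $E_y$:
\[
\|Q_yE_y\Pi_y\|_F^2\leq\|Q_yE_y^{1/2}\|_F^2\,\|E_y^{1/2}\Pi_y\|_F^2\leq w_y\tr E_y .
\]
The sampling error obeys $\|Q_y(G_y-\rho_y)\Pi_y\|_F^2\leq t_y^2\leq w_yt_y$, because $Q_y,\Pi_y\preceq S_y$. So \eqref{eq:obs} implies
\[
f_l(V)\leq\frac{2\eta}{r}\sum_y(\tr E_y+t_y)\leq\frac{4n\eta^2}{r}.
\]

Next, $\|\A_y(W)\|_F\leq\|Q_yW_y\|_F\|U_y\|_F$. By \eqref{eq:w} and Lem.~\ref{lem:tangent}(a),
\[
\langle W,\F_lW\rangle\leq\sum_y\|Q_yW_y\|_F^2\leq\|W\|_F^2 .
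\]

Finally, the Cauchy--Schwarz inequality and Lem.~\ref{lem:tangent}(b) give
\[
\tr(\K_l\F_l)\geq\frac\eta r\cdot\frac{\big(\sum_y\sqrt{\tr(\K_l\A_y^*\A_y)}\big)^2}{\sum_yw_y}\geq\frac\eta r\cdot\frac{\tr\K_l}{r\Lambda_r^2\cdot4n\eta}=\gamma\tr\K_l.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We have $e^{-x}\leq1-x/2$ on $[0,1]$. Hence Thm.~\ref{thm:GT} and Lem.~\ref{lem:round} imply
\[
\tr\K_{l+1}\leq\tr(\K_le^{-\F_l})\leq(1-\gamma/2)\tr\K_l .
\]
Let $\F=\sum_{l\leq L}\F_l$. As $\tr\K_1\leq dr$, we obtain
\[
e^{-\lambda_{\min}(\F)}\leq\tr\K_{L+1}\leq dr\,e^{-\gamma L/2}\leq e^{-\gamma L/4},
\]
that is, $\F\succeq(\gamma L/4)\I$. The function $f=\sum_lf_l$ is a nonnegative quadratic with quadratic part $\F$ and minimizer $\widehat V$. Thus
\[
\frac{\gamma L}{4}\|\widehat V-V\|_F^2\leq\langle\widehat V-V,\F(\widehat V-V)\rangle=f(V)-f(\widehat V)\leq\frac{4nL\eta^2}{r}.
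\]
It follows that $\|\widehat V-V\|_F\leq8n\sqrt r\Lambda_r\eta$, and so $\|\widehat V-V\|_1\leq8nr\Lambda_r\eta$. For $Y=X_0+\widehat VU^*+U\widehat V^*$, the decomposition \eqref{eq:split} gives
\[
\|Y-\rho\|_1\leq\|X_0-\Pi\rho\Pi\|_1+2\|\widehat V-V\|_1+\tr E\leq18nr\Lambda_r\eta .
\]
Since $\rho$ is itself a state of rank at most $r$, we have $\|\Hr(Y)-\rho\|_1\leq2\|Y-\rho\|_1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:init}}
Fix an internal node $y$ and let $A=S_y\rho_yS_y$. Its rank is at most $\min\{r,2^{n-|y|}\}$. So there is a projection $P\preceq S_y$, of the same rank as $\Pi_y$, whose range contains that of $A$. By the choice of $\Pi_y$, we have $\tr((P-\Pi_y)G_y)\leq0$. As $\|P-\Pi_y\|\leq1$,
\[
\tr(S_y\rho_y)-\tr(\Pi_y\rho_y)=\tr\big((P-\Pi_y)A\big)\leq\tr\big((P-\Pi_y)(A-G_y)\big)\leq t_y .
\]
Moreover $\tr(S_y\rho_y)=\tr(\Pi_{y0}\rho_{y0})+\tr(\Pi_{y1}\rho_{y1})$. Hence the sum $\sum_{|y|=j}\tr(\Pi_y\rho_y)$, which equals $1$ at $j=n$, loses at most $\eta/n$ at each depth. At the root this gives $\tr(\Pi\rho)\geq1-\eta$. The second condition in \eqref{eq:cond} follows from \eqref{eq:probe} at the root.\qed

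\subsection{Proof of Theorem~\ref{thm:lower}}
Suppose the scheme uses $N$ copies, and put $N'=\max\{N,d/\vep^2\}$. Repeating it $Cn$ times and applying Thm.~\ref{thm:median} gives a nonadaptive scheme with at most $CnN'$ copies whose error exceeds $3\vep$ with probability at most $1/d$.

We apply this scheme to a random state. Let $R$ be a tensor product of $n$ independent Haar unitaries on $\C^2$, and let $u_x$, $x\in\{0,1\}^n$, be its columns. Let $g$ be a uniformly random unit vector in $\C^d$. Let $v_x$, $x\neq0$, have the density in Thm.~\ref{thm:vantrees}. All of these are independent. Set
\[
\psi=\sqrt{1-\|v\|^2}\,u_0+\sum_{x\neq0}v_xu_x,\qquad\rho(v)=\tfrac12(\psi\psi^*+gg^*),
\]
and note that $\|v\|^2\leq d\vep^2\leq d^{-3}$.

After the measurements, reveal $R$ and $g$, and choose $\widehat v\in[-\vep,\vep]^{d-1}$ so that $\rho(\widehat v)$ is nearest to the estimate. For two parameters $v,v'$ the inner product $\psi^*\psi'$ lies in $[0,1]$, so
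\[
\|\rho(v)-\rho(v')\|_1=\sqrt{1-(\psi^*\psi')^2}\geq\|\psi-\psi'\|/\sqrt2\geq\|v-v'\|/\sqrt2 .
\]
Thus $\|\widehat v-v\|^2\leq72\vep^2$ with probability at least $1-1/d$, and it never exceeds $4d\vep^2$. Consequently
\begin{equation}\label{eq:risk}
\E\|\widehat v-v\|^2\leq76\vep^2 .
\end{equation}

Consider one copy, measured with effects $\mu_sss^*$, so that $\sum_s\mu_s=d$. The outcome $s$ has probability $\frac12\mu_s(|s^*\psi|^2+|s^*g|^2)$, which is positive for almost every $g$. The Fisher information about $v_x$ therefore satisfies
\[
F_x\leq2\sum_s\mu_s\,\frac{|s^*\psi|^2}{|s^*\psi|^2+|s^*g|^2}\,\Big|s^*\frac{\partial\psi}{\partial v_x}\Big|^2 .
\]
The last factor is at most $2|s^*u_x|^2+4d^{-4}$, and $|s^*\psi|^2\leq z:=2|s^*u_0|^2+2d^{-3}$. The variable $|s^*g|^2$ has density at most $d$ on $[0,1]$. So the mean of the fraction over $g$ is at most $dz\log(1+1/z)\leq Cndz$.

Let $|x|$ be the Hamming weight of $x$. Because $s$ is a product vector,
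\[
\E\,|s^*u_0|^2|s^*u_x|^2=3^{-(n-|x|)}\,6^{-|x|}=\frac{\kappa_x}{d^2},\qquad\kappa_x:=\Big(\frac43\Big)^{n-|x|}\Big(\frac23\Big)^{|x|}\geq\frac1d .
\]
Also $\E|s^*u_0|^2=\E|s^*u_x|^2=1/d$. Combining these bounds gives $\E F_x\leq Cn(\kappa_x+d^{-2})\leq Cn\kappa_x$. This step uses the independence of the effects from $R$ and $g$.

Apply Thm.~\ref{thm:vantrees} conditionally on $R$, $g$, the chosen measurements and the other coordinates of $v$. Then average with Jensen's inequality. Since $N'\kappa_x\geq\vep^{-2}$,
\[
\E(\widehat v_x-v_x)^2\geq\frac1{Cn^2N'\kappa_x+\pi^2/\vep^2}\geq\frac{c}{n^2N'\kappa_x}.
\]
Now $\sum_{x\neq0}\kappa_x^{-1}=(9/4)^n-(3/4)^n$, so \eqref{eq:risk} forces $N'\geq c(9/4)^n/(n^2\vep^2)$. For large $n$ this exceeds $d/\vep^2$, and hence $N=N'$.\qed

\section{Conclusion and Future Direction}\label{sec:conclusion}
At every fixed rank, adaptive single-qubit measurements learn a state from $d^{1+o(1)}/\vep^2$ copies, which is the exponent attained by arbitrary measurements. From rank two on, nonadaptive single-qubit measurements have a strictly larger exponent.

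The factor $d^{o(1)}$ is polynomial in $n$ only for $r\leq2$. For larger ranks its constants are large, and the improvement over $3^n$ is asymptotic. The only superpolynomial loss comes from Lem.~\ref{lem:rank}. If that lemma holds with $\Lambda_k$ polynomial in $n$ and $k$, the same algorithms use $\mathrm{poly}(n,r)\,d/\vep^2$ copies at all ranks. We have counted copies only and make no claim about running time. It also remains open whether the bases can be fixed before each copy is measured, and what the exact nonadaptive exponent is.

\appendix
\section{Supplementary Results}
The following three results are standard.

\begin{theorem}[Golden--Thompson Inequality, \cite{Bha}]\label{thm:GT}
For Hermitian matrices $A$ and $B$, we have $\tr e^{A+B}\leq\tr(e^Ae^B)$.
\end{theorem}

\begin{theorem}[Median Selection, \cite{HS}]\label{thm:median}
Let $x_1,\dots,x_M$ be independent random points of a normed space, each within distance $t$ of a point $x$ with probability at least $2/3$. Among the closed balls centered at some $x_i$ that contain more than half of the points, take one of least radius. With probability at least $1-e^{-M/18}$, its center is within $3t$ of $x$. The rule does not require knowledge of $t$.
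\end{theorem}

\begin{theorem}[van Trees Inequality, \cite{GL}]\label{thm:vantrees}
Let $\theta$ have the density $\vep^{-1}\cos^2(\pi\theta/(2\vep))$ on $[-\vep,\vep]$. Suppose an observation takes finitely many values, with probabilities that are positive and smooth in $\theta$, and has Fisher information $F(\theta)$. Then every estimator satisfies $\E(\widehat\theta-\theta)^2\geq\big(\E F(\theta)+\pi^2/\vep^2\big)^{-1}$.
\end{theorem}

\section{Proofs of Technical Lemmas}\label{app:lemmas}
\subsection{Proof of Lemma~\ref{lem:probe}}
Let $m=n-j$ and $p_y=\tr\rho_y$. On each copy, follow the tree for $j$ qubits. Independently draw one of the $4^m$ Pauli strings $P$ uniformly. Measure each remaining qubit in an eigenbasis of its factor of $P$, and let $\xi=\pm1$ be the product of the observed eigenvalues. Put $Y^{(y)}=2^m\xi\,S_yPS_y$ if the node $y$ was reached, and $Y^{(y)}=0$ otherwise. The identities $\sum_P\tr(PA)P=2^mA$ and $\sum_PPAP=2^m\tr(A)I$ give
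\[
\E Y^{(y)}=S_y\rho_yS_y,\qquad\E\|Y^{(y)}\|_F^2=p_y\sum_P\|S_yPS_y\|_F^2=2^mp_y(\tr S_y)^2\leq4r^2d\,2^{-j}p_y .
\]
The average of $N_0$ samples thus has mean squared error at most $8r^3d\,2^{-j}p_y/N_0$ in trace norm. The empirical frequency of $y$ has mean squared error at most $p_y/N_0\leq d\,2^{-j}p_y/N_0$.

Take $N_0=\lceil Cr^3d/\eta^2\rceil$, and use $\lceil18\log(2d/\delta)\rceil$ independent groups of this size. Let $G_y$ and $\widehat p_y$ be selected from the group averages by Thm.~\ref{thm:median}. By Chebyshev's inequality and a union bound, with probability at least $1-\delta$ all $y$ satisfy
\[
\max\big\{\|G_y-S_y\rho_yS_y\|_1,\ |\widehat p_y-p_y|\big\}\leq\frac\eta2\sqrt{2^{-j}p_y}\leq\frac\eta4(p_y+2^{-j}).
\]
Set $t_y=\frac\eta3(\widehat p_y+2^{-j})>0$. On this event $t_y$ lies between $\frac\eta4(p_y+2^{-j})$ and $\frac{5\eta}{12}(p_y+2^{-j})$, which proves \eqref{eq:probe}.\qed

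\subsection{Proof of Lemma~\ref{lem:rank}}
Normalize $\|\bD\|_F=1$. Write $\bD=\bV Z^*$, where $Z$ has $\rank(\bD)\leq k$ orthonormal columns. For every orthonormal basis $\{s\}$,
\[
\sum_s\|s^*\bD s\|_F\leq\sum_s\|s^*\bV\|_F\|Z^*s\|\leq\|\bV\|_F\|Z\|_F\leq\sqrt k ,
\]
which is the upper bound. The lower bound is proved by induction on $k$. For a block of $b$ qubits we show that either measuring the block retains enough of the norm, or the rank can be halved at a cost of $4^b$.

\medskip\noindent\emph{Step 1: blocks.} Let $b\leq m$. Any tree on the first $b$ qubits can be continued optimally below each of its leaves. Hence
\begin{equation}\label{eq:diag}
\sum_{|y|=b}\loc{J_y^*\bD J_y}\leq\loc{\bD}.
\end{equation}
For any two unit product vectors $y,y'$ on these qubits we also have
\begin{equation}\label{eq:off}
\loc{J_y^*\bD J_{y'}}\leq2^b\loc{\bD}.
\end{equation}
Indeed, $J_y^*\bD J_{y'}$ depends linearly on $y'y^*$. Split each tensor factor of $y'y^*$ into its Hermitian and skew-Hermitian parts. This writes $y'y^*$ as a sum of $2^b$ matrices of the form $\sum_xc_xxx^*$, where $|c_x|\leq1$ and $\{x\}$ is a tensor product of orthonormal bases. Applying \eqref{eq:diag} to each of them proves \eqref{eq:off}.

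Taking $b=m$ and summing squares over all entries gives $\|\bD\|_F\leq4^n\loc{\bD}$, whatever the rank.

\medskip\noindent\emph{Step 2: a flat tree.} Following \cite{GHO}, we construct a tree with
\begin{equation}\label{eq:flat}
\|J_y^*\bD\|_F^2=\|\bD J_y\|_F^2=2^{-|y|}\qquad\mbox{for every node }y .
\end{equation}
At a node $y$, consider the marginals on the next qubit of $J_y^*(\sum_\alpha D_\alpha D_\alpha^*)J_y$ and $J_y^*(\sum_\alpha D_\alpha^*D_\alpha)J_y$. Their traceless parts correspond to two vectors in $\mathbb R^3$. Measuring along an axis orthogonal to both splits both traces equally between the children, which gives \eqref{eq:flat}.

If $k=1$, every leaf of this tree has $\|s^*\bD s\|_F=\|s^*\bV\|_F|Z^*s|=2^{-m}$. So $\loc{\bD}=1$, and the case $k=1$ is proved.

\medskip\noindent\emph{Step 3: slices.} Let $k\geq2$ and $h=\lfloor k/2\rfloor$. For a node $y$ of depth $b$ in the flat tree, put $\bV^{(y)}=2^{b/2}J_y^*\bV$ and $R^{(y)}=2^{b/2}Z^*J_y$. Call
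\[
2^{b/2}J_y^*\bD=\bV^{(y)}Z^*\qquad\mbox{and}\qquad2^{b/2}\bD J_y=\bV R^{(y)}
\]
the \emph{slices} at $y$. They have rank at most $k$ and, by \eqref{eq:flat}, unit Frobenius norm. Expand a slice by its singular value decomposition as $\bS=\bS'+\sum_{i>h}\bS_i$. Here $\bS'$ consists of the $h$ leading terms, and $\bS_i$ has rank one and norm $\sigma_i(\bS)$. We claim that
\begin{equation}\label{eq:halve}
4^b\loc{\bD}\geq\frac{\|\bS'\|_F}{\Lambda_h}-\sum_{i>h}\sigma_i(\bS).
\end{equation}
Suppose $\bS$ is a slice of the first kind. For each node $y'$ of depth $b$, \eqref{eq:off}, the induction hypothesis and the upper bound for rank one give
\[
2^{3b/2}\loc{\bD}\geq\loc{\bS J_{y'}}\geq\frac{\|\bS'J_{y'}\|_F}{\Lambda_h}-\sum_{i>h}\|\bS_iJ_{y'}\|_F .
\]
Move the last sum to the left and take the Euclidean norm over the $2^b$ nodes $y'$. The triangle inequality yields \eqref{eq:halve}. For a slice of the second kind, use $J_{y'}^*\bS$ in the same way.

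Let $\lambda(m)$ be the infimum of $\loc{\bD}$ over normalized families of rank at most $k$ on $m$ qubits, so that $\lambda(0)=1$. Since $J_y^*\bD J_y=2^{-b}\bV^{(y)}R^{(y)}$, \eqref{eq:diag} gives
\begin{equation}\label{eq:keep}
\loc{\bD}\geq\lambda(m-b)\min_{|y|=b}\|\bV^{(y)}R^{(y)}\|_F .
\end{equation}

\medskip\noindent\emph{Step 4: rank two.} Take $k=2$, $b=1$ and $\theta=1/(4n)$. If $\sigma_1-\sigma_2\geq\theta$ for $\bD$, then $\loc{\bD}\geq\theta$ by the rank one case and the triangle inequality. If $\sigma_1-\sigma_2\geq\theta$ for some slice, then $\loc{\bD}\geq\theta/4$ by \eqref{eq:halve}. Otherwise $R^{(y)}$ has two rows, $\|\bV^{(y)}\|_F=1$, and
\[
\|\bV^{(y)}R^{(y)}\|_F\geq\sigma_2(R^{(y)})\geq\frac{\sigma_2(\bV R^{(y)})}{\sigma_1(\bD)}\geq\frac{2^{-1/2}-\theta}{2^{-1/2}+\theta}\geq1-3\theta .
\]
By \eqref{eq:keep}, $\lambda(m)\geq\min\{\theta/4,(1-3\theta)\lambda(m-1)\}$. Hence $\lambda(m)\geq\frac\theta4(1-3\theta)^n\geq1/(64n)$.

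\medskip\noindent\emph{Step 5: rank $k\geq3$.} If $k\geq\log n$, then $n^{1-1/k}\geq n/e$ and the bound $4^n$ of Step~1 suffices. So assume $k<\log n$. Put $\theta=1/(4k\Lambda_h)$, fix an integer $B\geq1$, and take $b=\min\{B,m\}$, where $m\geq1$.

If some slice has $\sigma_{h+1}\leq\theta$, then its tail satisfies $\sum_{i>h}\sigma_i\leq1/(4\Lambda_h)$, and $\|\bS'\|_F\geq3/4$. So \eqref{eq:halve} gives $\loc{\bD}\geq4^{-B}/(2\Lambda_h)\geq4^{-B}\theta^2$. This case always occurs when $b=m$, since slices of the second kind then have one column.

Otherwise $\sigma_{h+1}(\bV^{(y)})>\theta$ and $\sigma_{h+1}(R^{(y)})\geq\sigma_{h+1}(\bV R^{(y)})>\theta$ for every $y$. Consider the span of the $h+1$ leading right singular vectors of $\bV^{(y)}$ and the span of the $h+1$ leading left singular vectors of $R^{(y)}$. They lie in a space of dimension at most $k<2h+2$, so they share a unit vector $z$. We can write $z=R^{(y)}x$ with $\|x\|\leq1/\theta$, while $\|\bV^{(y)}z\|_F\geq\theta$. Therefore $\|\bV^{(y)}R^{(y)}\|_F\geq\theta^2$, and \eqref{eq:keep} gives $\loc{\bD}\geq\theta^2\lambda(m-B)$.

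By induction on $m$, the two cases yield $\lambda(m)\geq4^{-B}\theta^{2\lceil m/B\rceil}$. Let $a=\log(1/\theta)>1$. If $a\leq n$, the choice $B=\lceil\sqrt{na}\,\rceil$ gives
\[
-\log\lambda(m)\leq(\sqrt{na}+1)\log4+2\sqrt{na}+2a\leq7\sqrt{na}.
\]
If $a>n$, the same bound follows from Step~1.

It remains to bound $a$. By \eqref{eq:Lambda}, $\log\Lambda_h\leq60n^{1-1/h}\leq60n^{1-2/k}$. Also $\log(4k)\leq k<\log n\leq3n^{1/3}\leq3n^{1-2/k}$. Thus $a\leq63n^{1-2/k}$, and
\[
-\log\lambda(m)\leq7\sqrt{63}\,n^{1-1/k}\leq60\,n^{1-1/k}.\qed
\]

\subsection{Proof of Lemma~\ref{lem:tangent}}
For any tree, put $P_j=\sum_{|y|=j}J_y\Pi_yJ_y^*$. Then $P_0=\Pi$, and $P_n$ is the projection onto the span of the leaves $s$ with $U^*s\neq0$. By \eqref{eq:Ay}, $P_{j+1}-P_j=\sum_{|y|=j}J_yQ_yJ_y^*$. Summing over $j$ gives
\begin{equation}\label{eq:telescope}
\sum_yJ_yQ_yJ_y^*=P_n-\Pi\preceq I ,
\end{equation}
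which proves (a).

For (b), let $\bW$ be the family obtained by applying $\K^{1/2}$ to an orthonormal basis of $\V$. Then $\|\bW\|_F^2=\tr\K$ and $\|\A_y(\bW)\|_F^2=\tr(\K\A_y^*\A_y)$. The family $\bW U^*$ has rank at most $r$ and the same Frobenius norm as $\bW$. By Lem.~\ref{lem:rank}, some tree satisfies
\[
\sum_{\text{leaves }s}\|s^*\bW U^*s\|_F\geq\sqrt{\tr\K}\big/\Lambda_r .
\]
For each leaf $s$ of this tree, either $s^*(I-P_n)=0$ or $U^*s=0$. Also $\Pi\bW=0$. So \eqref{eq:telescope} gives
\[
s^*\bW U^*s=\sum_ys^*J_yQ_yJ_y^*\bW U^*s=\sum_{y:\ s=y\otimes s'}(s')^*\A_y(\bW)\,s' ,
\]
where the last sum runs over the internal ancestors of $s$. For fixed $y$, the vectors $s'$ are the leaves of the subtree at $y$, and the family $\A_y(\bW)$ has rank at most $r$. The triangle inequality and the upper bound in Lem.~\ref{lem:rank} therefore yield
\[
\sqrt{\tr\K}\big/\Lambda_r\leq\sum_y\loc{\A_y(\bW)}\leq\sqrt r\sum_y\|\A_y(\bW)\|_F ,
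\]
which is (b).\qed

\end{document}
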